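\documentclass[a4paper,11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[body={15cm,21.5cm},centering]{geometry}

\newtheorem{lem}{Lemma}[section]
\newtheorem{theor}[lem]{Theorem}
\newtheorem{prop}[lem]{Proposition}
\newtheorem{cor}[lem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\Pm}{\mathbb P}
\newcommand{\one}{\mathbf 1}
\newcommand{\mean}{\operatorname{mean}}
\newcommand{\TV}{\operatorname{TV}}
\newcommand{\step}[1]{\medskip\noindent\textit{Step} #1.}

\title[Singular Vlasov limit from arbitrary configurations]{The Vlasov mean-field limit with singular forces from arbitrary initial configurations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider $N$ Newtonian particles in the mean-field scaling, interacting through an odd force of size $|x|^{-\alpha}$, without cutoff or noise. The force may be attractive or non-conservative. For $d\ge3$ and $\alpha<\frac12$, we prove that the particles follow the Vlasov characteristics for \emph{every} sequence of initial configurations whose empirical measures converge weakly to a bounded, compactly supported density. No separation, energy bound, rate of convergence or independence is required. In particular, every chaotic initial law remains chaotic. The main tool is a filter on velocities that cancels the forces inside bound clusters exactly. For $d\ge2$ and $\alpha<\frac13$, we also prove that the relative entropy with respect to a regular Vlasov solution satisfies $H_N(t)\le C(H_N(0)+1)$ for every initial law. This extends the estimate of Jabin and Wang to unbounded forces.
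\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{General overview}
Consider Newton's equations for $N$ particles $z_j=(x_j,v_j)\in\R^d\times\R^d$,
\begin{equation}\label{eq:N}
\dot x_j=v_j,\qquad \dot v_j=\tfrac1N\sum_{k\ne j}K(x_j-x_k),\qquad1\le j\le N.
\end{equation}
The empirical measure $\mu_N^t:=\frac1N\sum_j\delta_{z_j(t)}$ is expected to approach a solution of the Vlasov equation
\begin{equation}\label{eq:V}
\partial_tf+v\cdot\nabla_xf+(K\ast\rho)\cdot\nabla_vf=0,\qquad\rho:=\int_{\R^d}f\,dv,\qquad f|_{t=0}=f^\circ.
\end{equation}
For Lipschitz $K$, Braun and Hepp~\cite{BH} and Dobrushin~\cite{Dob} proved this as soon as $\mu_N^0\to f^\circ$ weakly. For singular forces, the usual results require much more from the initial data. We study two questions on whether this is necessary.
\begin{enumerate}[---]
\item \emph{Arbitrary configurations.}\\
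Does the limit hold for every weakly convergent sequence of initial data? Hauray~\cite{Hau} proved that it does for the one-dimensional Coulomb force, which is bounded. For forces of size $|x|^{-\alpha}$ with $\alpha<1$, the deterministic theorems of Hauray and Jabin~\cite{HJ07,HJ15} assume that the particles are evenly distributed down to a polynomially small scale, and are polynomially separated in phase space. The modulated energy method applies to monokinetic solutions~\cite[Appendix]{Ser}. We answer the question affirmatively for $d\ge3$ and $\alpha<\frac12$, whatever the sign of the force. Attractive forces are included, although the particles may then form arbitrarily tight bound clusters.
\smallskip\item \emph{Arbitrary laws.}\\
Is the relative entropy of the $N$-particle law with respect to $f^{\otimes N}$ controlled by its initial value? Jabin and Wang~\cite{JW} proved this for bounded forces. Their argument needs exponential moments of the instantaneous entropy production, which are in general infinite for a power singularity. We obtain the estimate for $d\ge2$ and $\alpha<\frac13$, again for either sign.
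\end{enumerate}

\subsection{Heuristics}
Both results come from bounds that hold on every solution of~\eqref{eq:N}, uniformly in $N$.
\begin{enumerate}[---]
\item \emph{Filtering of velocities.}\\
A pair with large relative velocity separates quickly, so its mutual force is integrable in time. This is the classical argument of Pfaffelmoser~\cite{Pfa}, also used in~\cite{HJ07,HJ15}. A slow pair may instead remain bound, and its time-integrated force admits no bound at all. We therefore merge nearby velocities into clusters by a Lipschitz map. A merged velocity is driven by the \emph{average} force on its cluster, in which internal forces cancel. Moreover, the proportion of unmerged pairs with relative velocity of order $a$ is $O(a)$. If accelerations are of order one, such a pair moves monotonically during a time $a$, over a distance $a^2$. These pairs thus contribute $a\cdot a^{-2\alpha}$ to the mean force, which is summable over dyadic $a\le1$ when $\alpha<\frac12$.
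\smallskip\item \emph{Interaction Morawetz estimate.}\\
As $K$ is odd, a pair contributes only $|K(x_j-x_k)||z_j-z_k|$ to the entropy production. On the other hand, the time integral of the pair average of $|v_j-v_k|^2|x_j-x_k|^{\alpha-1}$ at short distances is bounded. For $3\alpha<1$, the Cauchy--Schwarz inequality then bounds the singular part of the entropy production by the \emph{square root} of the number of close pairs. This square root does have exponential moments.
\end{enumerate}

\subsection{Setting}
Throughout, $d\ge2$ and $T>0$ are fixed. The force $K$ is locally Lipschitz on $\R^d\setminus\{0\}$ and satisfies
\begin{equation}\label{eq:K}
K(-x)=-K(x),\qquad|K(x)|\le C_0(1+|x|^{-\alpha}),\qquad0<\alpha<\tfrac12.
\end{equation}
We set $K(0):=0$. The model case is $K(x)=\pm x|x|^{-1-\alpha}$. A \emph{solution} of~\eqref{eq:N} means a classical solution on $[0,T]$ with pairwise distinct positions. Lebesgue-almost every initial configuration yields one, see Lemma~\ref{lem:global}.

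We write $x_{jk}:=x_j-x_k$ and $v_{jk}:=v_j-v_k$, and $\rho_N^t$ denotes the spatial marginal of $\mu_N^t$. Implicit constants may depend on $d$, $T$, the constants in the assumptions on $K$, and the limiting data. They never depend on $N$ or on the particle configuration.

\subsection{Main results}

\subsubsection{Arbitrary configurations}
Our first result is deterministic. It is proved in Section~\ref{sec:det}.

\begin{theor}\label{th:det}
Let $d\ge3$. Assume~\eqref{eq:K} and
\begin{equation}\label{eq:DK}
|\nabla K(x)|\le C_0(1+|x|^{-1-\alpha}).
\end{equation}
Let $f^\circ$ be a bounded, compactly supported probability density. Let $f$ be the unique bounded, compactly supported, nonnegative weak solution of~\eqref{eq:V} on $[0,T]$, and let $\Phi_t$ be its characteristic flow. Then every sequence of solutions of~\eqref{eq:N} such that $\mu_N^0\to f^\circ$ weakly satisfies
\begin{equation}\label{eq:concl}
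\mathcal E_N\,:=\,\frac1N\sum_{j=1}^N\min\Big\{1,\sup_{0\le t\le T}\big|z_j(t)-\Phi_t(z_j(0))\big|\Big\}\,\xrightarrow{N\uparrow\infty}\,0.
\end{equation}
In particular, $\mu_N^t\to f_t$ weakly, uniformly for $t\in[0,T]$.
\end{theor}

Equivalently, for every $\e>0$ there is a weak neighborhood of $f^\circ$ such that $\mathcal E_N<\e$ whenever $\mu_N^0$ lies in it and $N$ is large. Recall that symmetric laws are $f^\circ$-chaotic if and only if $\mu_N^0\to f^\circ$ in probability~\cite{Szn}. This gives the first item below, and Sanov's theorem gives the second.

\begin{cor}
Under the assumptions of Theorem~\ref{th:det}, let the initial data be random, with a symmetric density $F_N^\circ$.
\begin{enumerate}[(i)]
\item If $(F_N^\circ)_N$ is $f^\circ$-chaotic, then any fixed number of trajectories converge in law to independent Vlasov characteristics.
\item If $F_N^\circ=(f^\circ)^{\otimes N}$, then for every $\e>0$ there is $c>0$ such that $\Pm[\mathcal E_N\ge\e]\le e^{-cN}$ for all large $N$.
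\end{enumerate}
\end{cor}

\subsubsection{Arbitrary laws}
Our second result is quantitative and uses no bound on $\nabla K$. We measure the non-repulsive part of the force by an exponent $\beta\in(0,\alpha]$, and assume
\begin{equation}\label{eq:beta}
\operatorname{dist}\big(K(x),\{sx:s\ge0\}\big)\le C_0(1+|x|^{-\beta}),\qquad2\alpha+\beta<1.
\end{equation}
This holds for every odd force if $\alpha<\frac13$, and for every repulsive central force if $\alpha<\frac12$. The proof is given in Section~\ref{sec:ent}.

\begin{theor}\label{th:ent}
Let $d\ge2$ and assume~\eqref{eq:K} and~\eqref{eq:beta}. Let $f>0$ be a $C^1$ solution of~\eqref{eq:V} on $[0,T]$ with unit mass, such that
\begin{equation}\label{eq:reg}
\sup_{0\le t\le T}\Big(\|\rho_t\|_{L^\infty}+\|\nabla_v\log f_t\|_{W^{1,\infty}}\Big)<\infty,\qquad\int e^{\theta|v|}f^\circ<\infty\quad\text{for some $\theta>0$}.
\end{equation}
Let $F_N^\circ$ be any probability density on $(\R^{2d})^N$ and let $F_N^t$ be its evolution by~\eqref{eq:N}. Then $H_N(t):=\int F_N^t\log(F_N^t/f_t^{\otimes N})$ satisfies
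\begin{equation}\label{eq:H}
\sup_{0\le t\le T}H_N(t)\,\lesssim\,H_N(0)+1.
\end{equation}
If $F_N^\circ=(f^\circ)^{\otimes N}$, there is in addition $p>1$, independent of $N$, such that
\begin{equation}\label{eq:Lp}
\sup_{0\le t\le T}\int\big(F_N^t/f_t^{\otimes N}\big)^pf_t^{\otimes N}\,\lesssim\,1.
\end{equation}
\end{theor}

In particular, the property $H_N=o(N)$ is propagated. By the inequalities of H\"older and Hoeffding, \eqref{eq:Lp} also yields Gaussian concentration for independent data: for $|\varphi|\le1$ and $t\le T$,
\[\Pm\Big[\Big|\int\varphi\,d(\mu_N^t-f_t)\Big|\ge\e\Big]\lesssim e^{-cN\e^2}.\]
Since $\log f$ is transported by the flow, assumption~\eqref{eq:reg} holds for data such as $f^\circ\propto\exp(-\sqrt{1+|z|^2})$ as long as $K\ast\rho$ is bounded in $W^{2,\infty}$.

\subsection{Comparison to results for independent data}
Much more singular forces can be treated when the initial data are independent. Bresch, Duerinckx and Jabin~\cite{BDJ} covered locally square-integrable forces. Duerinckx and Jabin reached the two-dimensional Coulomb force~\cite{DJa} and, for short times, $\alpha<9-\sqrt{51}$ in dimension three~\cite{DJb}. He and Lin~\cite{HLa,HLb} treated the three-dimensional Coulomb and Newton forces for short times. Our theorems do not improve these exponents. They concern the initial data that such results leave out: atypical configurations and strongly correlated laws.

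Our range of exponents is probably not optimal. A statement without any energy assumption, like Theorem~\ref{th:det}, can only be expected when the potential is locally bounded, that is, for $\alpha<1$. We do not reach the range $\frac12\le\alpha<1$, nor the case $d=2$ of that theorem.

\section{Filtering of velocities}

\subsection{A merging map}
Given $J\subset\{1,\ldots,N\}$, $\lambda>0$ and $u\in\R^J$, let $P_\lambda u$ be the unique minimizer of
\[w\mapsto\tfrac12\sum_{j\in J}(w_j-u_j)^2+\tfrac\lambda N\sum_{j,k\in J,\ j<k}|w_j-w_k|.\]
This map is known in statistics as convex clustering~\cite{HJBV}. It is a form of isotonic regression, and it also describes one-dimensional gravitating sticky particles~\cite{BGSW}. By convexity, $w=P_\lambda u$ if and only if there are numbers $s_{jk}=-s_{kj}\in[-1,1]$ such that
\begin{equation}\label{eq:EL}
u_j=w_j+\tfrac\lambda N\sum_{k\in J}s_{jk},\qquad s_{jk}=1\quad\text{whenever $w_j>w_k$}.
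\end{equation}
The level sets of $j\mapsto w_j$ are called the \emph{clusters} of $w$.

\begin{lem}\label{lem:P}
Let $w=P_\lambda u$.
\begin{enumerate}[(i)]
\item We have $\|w-u\|_\infty\le\lambda|J|/N$, and $P_\lambda$ is $1$-Lipschitz for the maximum norm.
\item If $w_j>w_k$, then $u_j-u_k\ge w_j-w_k$. In particular, $u_j=u_k$ implies $w_j=w_k$.
\item If $w_j>w_k$, then every interval $\mathcal J$ containing $u_j$ and $u_k$ satisfies
\[\tfrac1N\#\{l:u_l\in\mathcal J\}\le|\mathcal J|/\lambda.\]
\item If $u$ is a Lipschitz function of time, then $\dot w_j=\mean_{l\in C}\dot u_l$ at almost every time, where $C$ is the current cluster of $j$.
\end{enumerate}
\end{lem}

\begin{proof}
The first bound in~(i) follows from~\eqref{eq:EL}. Next let $w'=P_\lambda u'$, and let $S$ be the set of indices where $w-w'$ is maximal. For $j\in S$ and $k\notin S$ we have $w_j-w_k>w_j'-w_k'$, hence $s_{jk}\ge s_{jk}'$. Averaging~\eqref{eq:EL} over $S$ and using antisymmetry gives $\max(w-w')\le\mean_S(u-u')$. This proves~(i).

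If $w_j>w_k$, then $s_{jl}\ge s_{kl}$ for every $l$, since either $s_{jl}=1$ or $s_{kl}=-1$. This proves~(ii).

For~(iii), set $J_+:=\{l:w_l\ge w_j\}$ and $J_-:=J\setminus J_+$. The sets $A_\pm:=\{l\in J_\pm:u_l\in\mathcal J\}$ are nonempty. Averaging~\eqref{eq:EL} over each of them, the internal terms cancel and we get
\begin{align*}
\mean_{A_+}u&\ge w_j+\tfrac\lambda N\big(|J_-|-|J_+|+|A_+|\big),\\
\mean_{A_-}u&\le w_j+\tfrac\lambda N\big(|J_-|-|J_+|-|A_-|\big).
\end{align*}
Both means lie in $\mathcal J$, so~(iii) follows by subtraction.

Finally, averaging~\eqref{eq:EL} over the cluster $C$ of $j$ shows that $w_j-\mean_Cu$ depends only on the ordered partition of $J$ into clusters. There are finitely many ordered partitions, and the derivative of a Lipschitz function vanishes almost everywhere on each level set. This proves~(iv).
\end{proof}

\subsection{Impulse estimate}
The following is our main estimate. To allow for localization in space, we state it for a subsystem that particles may enter or leave.

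\begin{prop}\label{prop:imp}
Let $I=[t_0,t_0+\tau]$, let $x_1,\ldots,x_N\in C^2(I;\R^d)$ be pairwise distinct at each time, and set $v_j:=\dot x_j$. Let $J(t)\subset\{1,\ldots,N\}$ change finitely many times. Let $M>0$ be such that $|J(t_0)|$ plus the total number of entries and exits is at most $NM$. Assume that for $j\in J(t)$,
\[\dot v_j=F+b_j+c_j+\tfrac1N\sum_{k\in J(t)\setminus\{j\}}K_{jk},\qquad K_{jk}=-K_{kj},\qquad|K_{jk}|\le2C_0|x_{jk}|^{-\alpha},\]
where $F$ is continuous in time and independent of $j$, and
\[\int_I\max_{j\in J(t)}|b_j|\,dt\le\bar b,\qquad\int_I\tfrac1N\sum_{j\in J(t)}|c_j|\,dt\le\bar c.\]
Given $\lambda>0$, set $\Gamma:=\tau^{1-\alpha}M^{2-3\alpha}\lambda^{-2\alpha}$. Then there are numbers $e_j\ge0$ with
\begin{equation}\label{eq:e}
\tfrac1N\sum_je_j\,\lesssim\,\bar c+\Gamma^{\frac1{1-\alpha}}+\Gamma(\lambda M^2+M\bar b)^\alpha,
\end{equation}
such that, whenever $j\in J(s)$ for all $s\in[t_0,t]$,
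\begin{equation}\label{eq:imp}
\Big|v_j(t)-v_j(t_0)-\int_{t_0}^tF\Big|\,\le\,C(\lambda M+\bar b)+e_j.
\end{equation}
\end{prop}

\begin{proof}
Subtracting a common motion, we may assume $F=0$. It suffices to treat one Cartesian component $y_j$ of $x_j$, and we set $u_j:=\dot y_j$. All sums run over $J(t)$. Simultaneous entries and exits are processed one at a time. We split the proof into five steps.

\step1 Iterated filter.\\
Let $n_*$ be a large integer and $\lambda_n:=2^{-n}\lambda$. At each time, define vectors in $\R^{J(t)}$ by
\[w^{n_*}:=u,\qquad w^n:=P_{\lambda_n}w^{n+1}\quad\text{for $0\le n<n_*$}.\]
We measure the interaction between distinct clusters by
\[X_n:=\int_I\tfrac1{N^2}\sum_{j\ne k}\one_{w_j^n\ne w_k^n}|x_{jk}|^{-\alpha}\,dt.\]
By Lemma~\ref{lem:P}(i), we have $\|w^n-u\|_\infty\le2\lambda M$.

When a particle $l$ enters or leaves, the other components of $w^n$ jump by at most $2\lambda/N$. Indeed, by~\eqref{eq:EL}, the presence of $l$ acts on them at level $n$ as a perturbation $\frac{\lambda_n}Ns_{jl}$ of the input, and the bound follows by iterating Lemma~\ref{lem:P}(i).

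Between these times, $w^n$ is Lipschitz. By Lemma~\ref{lem:P}(ii), each cluster of $w^n$ is a union of clusters of $w^{n+1}$. Iterating Lemma~\ref{lem:P}(iv) and using $K_{lk}=-K_{kl}$, we find for $j$ in a cluster $C$ of $w^n$,
\[\dot w_j^n=\mean_{l\in C}\dot u_l,\qquad|\dot w_j^n|\le\max_l|b_l|+g_j^n,\qquad g_j^n:=\mean_{l\in C}\Big(|c_l|+\tfrac1N\sum_{k\notin C}|K_{lk}|\Big).\]
Note that
\begin{equation}\label{eq:g}
\int_I\tfrac1N\sum_jg_j^n\,dt\,\lesssim\,\bar c+X_n.
\end{equation}
Hence~\eqref{eq:imp} holds with $e_j:=\int_I\one_{j\in J(t)}g_j^0\,dt$, and it remains to estimate $X_0$.

Let $V_n$ be $\frac1N$ times the sum over $j$ of the total variation of $w_j^n$ during the periods when $j\in J(t)$, jumps included. The above shows that
\begin{equation}\label{eq:Vn}
V_n\lesssim S+X_n,\qquad S:=\bar c+M\bar b+\lambda M^2.
\end{equation}

\step2 Weights detecting unmerged pairs.\\
Fix $n<n_*$ and $a\in2^\Z$. Write $w:=w^{n+1}$ and $s:=\min\{M,a/\lambda_n\}$, and define
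\[p_{jk}:=e^{-|w_j-w_k|/a},\qquad\nu_j:=\tfrac1N\sum_kp_{jk},\qquad\zeta_j:=(1+\nu_j/s)^{-2}.\]
We have
\begin{equation}\label{eq:schur}
\tfrac1N\sum_k\zeta_jp_{jk}\le s,\qquad\sup_{r\in\R}\tfrac1N\sum_j\zeta_je^{-|w_j-r|/a}\lesssim s.
\end{equation}
The first bound is immediate. For the second, cut $\R$ into intervals of length $a$. If one of them contains $Nm$ of the $w_j$, then $\nu_j\ge m/e$ for these indices. Their contribution to $\frac1N\sum\zeta_j$ is thus at most $m(1+\frac m{es})^{-2}\lesssim s$, and it remains to sum a geometric series.

Choose a Lipschitz function $\phi$ with $\one_{[1,2]}\le\phi\le\one_{[1/2,3]}$, and set
\[\omega_{jk}(t):=\zeta_j\,\phi\Big(\frac{w_j-w_k}a\Big)\quad\text{if $t\in I$ and $j,k\in J(t)$},\qquad\omega_{jk}(t):=0\quad\text{otherwise}.\]
By Lemma~\ref{lem:P}(ii) and~\eqref{eq:schur},
\begin{equation}\label{eq:om}
u_j-u_k\ge\tfrac a2\quad\text{on $\{\omega_{jk}>0\}$},\qquad\tfrac1{N^2}\sum_{j,k}\int_I\omega_{jk}\lesssim\tau Ms.
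\end{equation}
Suppose that $w_j^n>w_k^n$ and $w_j-w_k\in[a,2a]$. Applying Lemma~\ref{lem:P}(iii) to the intervals $[w_j-qa,w_j+qa]$ with $q\ge2$ gives $\nu_j\lesssim a/\lambda_n$. As also $\nu_j\le M$, we get $\omega_{jk}\gtrsim1$. Since $w_j^n>w_k^n$ implies $w_j>w_k$, it follows that
\begin{equation}\label{eq:Xom}
X_n\,\lesssim\,\sum_{a\in2^\Z}\tfrac1{N^2}\sum_{j\ne k}\int_I\omega_{jk}|y_j-y_k|^{-\alpha}\,dt.
\end{equation}

\step3 Proof that the total variations on $\R$ satisfy
\begin{equation}\label{eq:TV}
\tfrac1{N^2}\sum_{j,k}\TV(\omega_{jk})\,\lesssim\,s\big(M+V_{n+1}/a\big).
\end{equation}
While $J$ is constant, we have
\[|\dot\omega_{jk}|\lesssim\zeta_jp_{jk}\frac{|\dot w_j|+|\dot w_k|}a+\zeta_jp_{jk}\frac{|\dot\nu_j|}{s+\nu_j},\qquad|\dot\nu_j|\le\tfrac1N\sum_lp_{jl}\frac{|\dot w_j|+|\dot w_l|}a.\]
Applying $\frac1N\sum_k$ to the second term of the first bound gives at most $\zeta_j|\dot\nu_j|$. Hence, by~\eqref{eq:schur},
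\[\tfrac1{N^2}\sum_{j,k}|\dot\omega_{jk}|\,\lesssim\,\frac sa\,\tfrac1N\sum_j|\dot w_j|.\]

Now suppose that a particle $l$ enters. First move the old components of $w$ linearly to their new values; the same computation bounds the resulting variation. Then insert $w_l$. By~\eqref{eq:schur}, the new pairs contribute $O(s/N)$. Each old $\nu_j$ increases by $p_{jl}/N$, so that $\zeta_j$ decreases by at most $2\zeta_jp_{jl}/(N(s+\nu_j))$, in terms of the old values. The old pairs therefore contribute $\lesssim N^{-2}\sum_j\zeta_jp_{jl}\lesssim s/N$.

An exit is the same operation reversed. There are at most $NM$ entries and exits, and the endpoints of $I$ contribute $O(Ms)$. This proves~\eqref{eq:TV}.

\step4 Proof that
\begin{equation}\label{eq:rec}
X_n\,\lesssim\,4^{\alpha n}\,\Gamma\,(S+X_{n+1})^\alpha.
\end{equation}
Let $\omega\ge0$ be piecewise Lipschitz and supported in $I$, and let $y\in C^1(I)$ satisfy $\dot y\ge a/2$ on $\{\omega>0\}$. For almost every $h>0$, the set $\{\omega>h\}$ consists, up to finitely many points, of a finite number $q(h)$ of intervals, and $\int_0^\infty q\lesssim\TV(\omega)$. On such an interval of length $\ell$, the integral of $|y|^{-\alpha}$ is $\lesssim a^{-\alpha}\ell^{1-\alpha}$. H\"older's inequality, applied to the sum over intervals and then to the integral over $h$, yields
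\[\int\omega|y|^{-\alpha}\,\lesssim\,a^{-\alpha}\Big(\int\omega\Big)^{1-\alpha}\TV(\omega)^\alpha.\]
Insert this into~\eqref{eq:Xom}, apply H\"older's inequality to the sum over pairs, and use~\eqref{eq:om} and~\eqref{eq:TV}. We obtain
\[X_n\,\lesssim\,(\tau M)^{1-\alpha}\sum_{a\in2^\Z}\min\{M,a/\lambda_n\}\,a^{-2\alpha}(Ma+V_{n+1})^\alpha.\]
As $0<\alpha<\frac12$, the terms decay geometrically on both sides of $a=\lambda_nM$. The sum is thus $\lesssim M(\lambda_nM)^{-2\alpha}(\lambda_nM^2+V_{n+1})^\alpha$. Combined with~\eqref{eq:Vn}, this is~\eqref{eq:rec}.

\step5 Conclusion.\\
By Young's inequality and $\frac\alpha{1-\alpha}<1$, the bound~\eqref{eq:rec} implies
\[X_n\le C4^n\big(\Gamma S^\alpha+\Gamma^{\frac1{1-\alpha}}\big)+\tfrac18X_{n+1},\]
and therefore $X_0\lesssim\Gamma S^\alpha+\Gamma^{1/(1-\alpha)}+8^{-n_*}X_{n_*}$. The quantity $X_{n_*}$ does not depend on $n_*$, and it is finite because the positions are distinct. We can thus choose $n_*$ so that the last term is at most $\Gamma^{1/(1-\alpha)}$. As $\Gamma\bar c^\alpha\le\bar c+\Gamma^{1/(1-\alpha)}$, the bound~\eqref{eq:e} follows from~\eqref{eq:g}.
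\end{proof}

\subsection{A priori estimates}
We record three consequences for the full system.

\begin{lem}\label{lem:global}
Every solution of~\eqref{eq:N} satisfies, for all $r>0$,
\begin{equation}\label{eq:global}
\tfrac1N\sum_j\sup_{0\le t\le T}|v_j(t)-v_j(0)|\lesssim1,\qquad\int_0^T\!\!\int_{|x|\le r}|v|\,d\mu_N^t\,dt\lesssim1+r.
\end{equation}
Moreover, almost every initial configuration yields a solution, and the resulting flow preserves the Lebesgue measure.
\end{lem}

\begin{proof}
For the first bound, apply Proposition~\ref{prop:imp} to all the particles, with $M=\lambda=1$, $F=c_j=0$ and $K_{jk}=K(x_{jk})\one_{|x_{jk}|\le1}$. The remaining force $b_j$ is bounded.

For the second, set $W_j:=\sup_t|v_j(t)-v_j(0)|$. If $|v_j(0)|\le2W_j$, the path $x_j$ has length at most $3TW_j$. Otherwise, the component of $v_j(t)$ along $v_j(0)$ is at least $\frac13|v_j(t)|$, so the part of the path in $\{|x|\le r\}$ has length at most $6r$.

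Finally, fix $N$ and a bounded set of initial data. By~\eqref{eq:global}, which is uniform over shorter time intervals, positions and velocities remain bounded as long as the solution exists. A solution that breaks down must therefore have a minimal interparticle distance reaching every small $\e$. This distance is then $O(\e)$ at some earlier time in $\e\Z$. By Liouville's theorem, these initial data have measure $O(\e^{d-1})$, which tends to $0$.
\end{proof}

\section{Arbitrary configurations}\label{sec:det}

This section is devoted to the proof of Theorem~\ref{th:det}. We compare the particles with the characteristics of their own field, cut off at a small scale $\delta$ independent of $N$.

Given $R\ge1$ and a large integer $n$, set
\[\tau:=T/n,\qquad\delta:=(R+1)\tau,\qquad\Delta:=\delta^{\frac23(1+\alpha)}.\]
As $\alpha<\frac12$, we have $\delta/\Delta\to0$ when $n\uparrow\infty$. We assume $\delta\le\Delta\le\frac1{10}$. Choose a smooth $\chi:\R^d\to[0,1]$ that vanishes for $|x|\le\frac12$ and equals $1$ for $|x|\ge1$. Given a solution of~\eqref{eq:N}, define
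\[K^\delta:=\chi(\tfrac\cdot\delta)K,\qquad E(t,\cdot):=K^\delta\ast\rho_N^t,\qquad G(t,y):=1+\int_{|x-y|\le1}\frac{d\rho_N^t(x)}{(\delta+|x-y|)^{1+\alpha}}.\]
Then $|\nabla E|\lesssim G$ by~\eqref{eq:K} and~\eqref{eq:DK}.

\subsection{Local analysis}
A \emph{cell} is a pair $Q=(I,y)$, where $I=[t_0,t_0+\tau]\subset[0,T]$ with $t_0\in\tau\Z$, and $y\in d^{-1/2}\delta\Z^d$. We write $B_m$ for the closed ball of center $y$ and radius $m\delta$, and set
\[M_Q:=\rho_N^{t_0}(B_6)+\frac1\delta\int_I\int_{x\in B_6}|v|\,d\mu_N^t\,dt,\qquad G_Q:=\int_IG(t,y)\,dt.\]
Testing $\rho_N^t$ with a $\delta^{-1}$-Lipschitz cutoff gives $\rho_N^t(B_5)\le M_Q$ for all $t\in I$. By~\eqref{eq:global}, we also have
\begin{equation}\label{eq:sumM}
\sum_{Q:\,|y|\le r}M_Q\,\lesssim_{R,r}\,\delta^{-1}.
\end{equation}

\begin{lem}\label{lem:local}
Let $L\ge1$ and let $Q$ be a cell such that
\begin{equation}\label{eq:light}
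M_Q\le L\delta^{1+2\alpha},\qquad G_Q\le L.
\end{equation}
Then there are $e_j^Q\ge0$ with $\frac1N\sum_je_j^Q\lesssim_L\delta^2M_Q$ such that, whenever $t\in I$ and $x_j([t_0,t])\subset B_2$,
\[\Big|v_j(t)-v_j(t_0)-\int_{t_0}^tE(s,y)\,ds\Big|\,\le\,C\big(\delta^{-2\alpha}M_Q+\delta G_Q\big)+e_j^Q.\]
\end{lem}

\begin{proof}
We may assume $M_Q>0$. For $r\in[3\delta,4\delta]$, set $J(t):=\{j:|x_j(t)-y|<r\}$. The equations for these particles have the form in Proposition~\ref{prop:imp}, with $F(t)=E(t,y)$, $K_{jk}=K(x_{jk})$, and
\begin{align*}
b_j&:=\tfrac1N\sum_{x_k\notin B_5}\big(K(x_j-x_k)-K(y-x_k)\big)-\tfrac1N\sum_{x_k\in B_5}K^\delta(y-x_k),\\
c_j&:=\tfrac1N\sum_{k\notin J(t),\ x_k\in B_5}K(x_{jk}).
\end{align*}
By~\eqref{eq:K} and~\eqref{eq:DK}, we have $|b_j|\lesssim\delta G(t,y)$, so that $\bar b\lesssim\delta G_Q$.

We choose $r$ by averaging. By the area formula, the total number of times at which a particle lies on the sphere $|x-y|=r$ has average at most $NM_Q$. A given pair is separated by this sphere for a proportion at most $|x_{jk}|/\delta$ of the radii. The average of $\int_I\frac1N\sum_j|c_j|$ is therefore bounded by
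\[C\int_I\tfrac1{N^2}\sum_{x_j,x_k\in B_5}\frac{|x_{jk}|^{1-\alpha}}\delta\,dt\,\lesssim\,\delta^{1-\alpha}M_Q^2.\]
By Markov's inequality, some radius allows us to take $M=CM_Q$ and $\bar c\lesssim\delta^{1-\alpha}M_Q^2\lesssim_L\delta^2M_Q$.

Now take $\lambda:=\delta^{-2\alpha}$. By~\eqref{eq:light}, we have $\lambda M+\bar b\lesssim_L\delta$ and $\gamma:=M^{1-2\alpha}\lambda^{-2\alpha}\lesssim_L\delta$. Hence
\[\Gamma^{\frac1{1-\alpha}}=\tau M\gamma^{\frac1{1-\alpha}}\lesssim_L\delta^2M,\qquad\Gamma(\lambda M^2+M\bar b)^\alpha=\tau^{1-\alpha}M\gamma(\lambda M+\bar b)^\alpha\lesssim_L\delta^2M,\]
and Proposition~\ref{prop:imp} gives the conclusion.
\end{proof}

\subsection{Regular characteristics}
Let $\Psi_t=(X_t,V_t)$ be the flow of $(v,E(t,x))$. It preserves the Lebesgue measure, so that for $h\ge0$,
\begin{equation}\label{eq:vol}
\int\one_{|V_t(z)|\le R}\,h(X_t(z))\,f^\circ(z)\,dz\,\lesssim\,R^d\|h\|_{L^1}.
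\end{equation}
As in the theory of flows of Sobolev fields~\cite{DL,CDL}, we use this to discard a small set of bad characteristics. Set $G^*(t,x):=\sup_{|y-x|\le4\Delta}G(t,y)$, and let $\mathcal Q(z)$ be the family of cells such that $|X_{t_0}(z)-y|\le2\Delta$.

\begin{lem}\label{lem:reg}
For every $\e>0$ there are $R,L\ge1$, independent of $N$, $n$ and the solution, such that the following holds. Outside a set of $f^\circ$-measure at most $\e$, every $z\in\operatorname{supp}f^\circ$ satisfies
\begin{equation}\label{eq:good}
\sup_{t\le T}|V_t(z)|\le R,\qquad\int_0^TG^*(t,X_t(z))\,dt\le L,\qquad\sum_{Q\in\mathcal Q(z)}M_Q\le L\delta^{1+2\alpha}.
\end{equation}
\end{lem}

\begin{proof}
Let $f^\circ$ be supported in $\{|z|\le R_0\}$. For $\sigma\in(0,1)$, splitting the convolution at distance $\sigma$ gives $|E(t,\cdot)|\le2C_0\sigma^{-\alpha}+h_t$ with $\|h_t\|_{L^1}\lesssim\sigma^{d-\alpha}$. Take $R:=R_0+1+2C_0T\sigma^{-\alpha}$. If $|V_t(z)|$ reaches $R$, then $\int_0^T\one_{|V_t|\le R}h_t(X_t)\,dt\ge1$. By~\eqref{eq:vol}, we deduce
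\begin{equation}\label{eq:tight}
f^\circ\Big(\sup_{t\le T}|V_t|>R\Big)\lesssim\sigma^{d-(d+1)\alpha},
\end{equation}
whatever the value of $\delta$. The exponent is positive, and we fix $\sigma$ so that this measure is at most $\e/3$.

The function $G^*-1$ is bounded by the convolution of $\rho_N^t$ with
\[\delta^{-1-\alpha}\one_{|x|\le8\Delta}+C|x|^{-1-\alpha}\one_{|x|\le2}.\]
As $d\ge3$, we have $\Delta^d\le\delta^{2+2\alpha}$, so this kernel is bounded in $L^1$. The second condition in~\eqref{eq:good} then follows from~\eqref{eq:vol} and Markov's inequality.

If the first condition holds, all cells of $\mathcal Q(z)$ satisfy $|y|\le R':=R_0+RT+1$. By~\eqref{eq:vol} and~\eqref{eq:sumM}, the $f^\circ$-integral of $\sum_{\mathcal Q(z)}M_Q$ over such $z$ is $\lesssim_R\Delta^d\delta^{-1}\le\delta^{1+2\alpha}$. We conclude again by Markov's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th:det}}
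As $\mu_N^0\to f^\circ$ weakly, there are couplings $\pi_N$ of a uniform index $j\in\{1,\ldots,N\}$ and a point $z$ of law $f^\circ$ such that $|z_j(0)-z|\to0$ in $\pi_N$-probability. We split the proof into three steps.

\step1 Proof that, for a suitable choice $\delta=\delta_N\to0$, the corresponding flows $\Psi^N$ satisfy
\begin{equation}\label{eq:shadow}
\sup_{t\le T}|z_j(t)-\Psi_t^N(z)|\to0\qquad\text{in $\pi_N$-probability}.
\end{equation}
Fix $\e>0$ and take $R,L,R'$ from Lemma~\ref{lem:reg} and its proof. Let $e_j$ be the sum of $e_j^Q$ over all cells with $|y|\le R'$ that satisfy~\eqref{eq:light}. By Lemma~\ref{lem:local} and~\eqref{eq:sumM},
\begin{equation}\label{eq:etot}
\tfrac1N\sum_je_j\lesssim_{R,L}\delta.
\end{equation}
Let $z$ satisfy~\eqref{eq:good}, let $j$ be any index, and set $D(t):=|z_j(t)-\Psi_t(z)|$. Suppose that $D\le\Delta$ on $[0,t]$, so that $|v_j|\le R+1$ there.

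For each time interval $I$ of the grid with $t_0\le t$, choose a lattice point $y$ with $|x_j(t_0)-y|\le\delta$. Then $Q=(I,y)$ belongs to $\mathcal Q(z)$, and $x_j$ stays in $B_2$ during $I\cap[0,t]$. Moreover, $|X_s(z)-y|\le3\Delta$ for all $s\in I$, so that $G_Q\le\int_IG^*(s,X_s(z))\,ds$. Hence $Q$ satisfies~\eqref{eq:light}. For $s\in I\cap[0,t]$, we also have
\[|E(s,y)-E(s,X_s(z))|\lesssim G^*(s,X_s(z))\,(D(s)+\delta).\]
Summing the estimates of Lemma~\ref{lem:local} over these cells and using~\eqref{eq:good}, we get
\[D(t)\,\lesssim\,D(0)+L\delta+e_j+\int_0^tG^*(s,X_s(z))\,D(s)\,ds.\]
Gr\"onwall's inequality yields $D(t)\lesssim_LD(0)+\delta+e_j$.

If $D(0)\le\delta$ and $e_j\le\sqrt{\delta\Delta}$, this bound is less than $\Delta/2$ for $n$ large. By continuity, we then have $D\le\Delta$ on all of $[0,T]$. Using~\eqref{eq:etot} and Markov's inequality, we conclude that
\[\limsup_{N\uparrow\infty}\pi_N\Big(\sup_{t\le T}|z_j(t)-\Psi_t(z)|>\Delta\Big)\,\le\,\e+C_{R,L}\sqrt{\delta/\Delta}.\]
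Letting $n\uparrow\infty$ and then $\e\downarrow0$, a diagonal argument gives~\eqref{eq:shadow}.

\step2 Uniqueness for the Vlasov equation.\\
We recall the standard argument. As $1+\alpha<d$, a bounded, compactly supported solution has a Lipschitz field, and is thus the push-forward of $f^\circ$ by its flow. Given two such solutions with flows $\Phi,\Phi'$, set $W(t):=\int|\Phi_t-\Phi_t'|f^\circ$. We use
\[|K(x)-K(x')|\lesssim|x-x'|\big(1+|x|^{-1-\alpha}+|x'|^{-1-\alpha}\big),\]
and integrate each singular factor against the corresponding bounded spatial density. This gives $W(t)\lesssim\int_0^tW$, hence $W=0$.

\step3 Identification of the limit.\\
Write $E_N:=K^{\delta_N}\ast\rho_N$. The densities $h_N^t:=f^\circ\circ(\Psi_t^N)^{-1}$ are bounded by $\|f^\circ\|_{L^\infty}$ and are tight by~\eqref{eq:tight}. They solve the linear transport equation with field $E_N$, which is bounded in $L^\infty_tL^1_{\mathrm{loc}}$. They are therefore equicontinuous in time as distributions. Along a subsequence, $h_N^t$ converges weakly to a bounded probability density $h_t$ for every $t$. By~\eqref{eq:shadow}, we also have $\mu_N^t\to h_t$.

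Let $\varrho_t$ be the spatial density of $h_t$. Splitting $K$ into a bounded continuous part and a part that is small in $L^1$, we find that $E_N\to K\ast\varrho$ in $L^1_{\mathrm{loc}}([0,T]\times\R^d)$. Hence $h$ is a weak solution of~\eqref{eq:V}.

By~\eqref{eq:global} and the compact support of $f^\circ$, we have $\int|v|h_t\lesssim1$. Interpolating with the $L^\infty$ bound shows that $\varrho_t$ is bounded in $L^{1+1/d}$. Since $(d+1)\alpha<d$, the field $K\ast\varrho$ is bounded, and so $h$ remains compactly supported. By Step~2, $h=f$ and the whole sequence converges. (Applied to independent samples of $f^\circ$, this argument also proves that $f$ exists.)

Finally, as $K\ast\rho$ is Lipschitz,
\[\sup_{t\le T}|\Psi_t^N(z)-\Phi_t(z)|\,\lesssim\,\int_0^T|E_N-K\ast\rho|(t,X_t^N(z))\,dt.\]
The right-hand side tends to $0$ in $f^\circ$-measure by~\eqref{eq:vol} and~\eqref{eq:tight}. Together with~\eqref{eq:shadow} and the Lipschitz continuity of $\Phi_t$, this proves~\eqref{eq:concl}.\qed

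\section{Arbitrary laws}\label{sec:ent}

This section is devoted to the proof of Theorem~\ref{th:ent}. We set $\kappa:=\frac12(1-2\alpha-\beta)>0$. For a configuration $Z=(z_1,\ldots,z_N)$ with distinct positions, define
\[\mathcal P(Z):=1+\tfrac1N\sum_j|v_j|,\qquad\mathcal D(Z):=\tfrac1{N^2}\sum_{j\ne k}|v_{jk}|^2|x_{jk}|^{\beta-1}\one_{|x_{jk}|\le1}.\]

\subsection{Interaction Morawetz estimate}
The following is a particle version of the interaction Morawetz inequality~\cite{CKSTT}; see~\cite{CH} for related functionals for the Vlasov--Poisson system. We use a H\"older continuous multiplier, which absorbs the non-repulsive part of the force.

\begin{lem}\label{lem:mor}
Every solution of~\eqref{eq:N} satisfies $\int_0^T\mathcal D(Z(t))\,dt\lesssim\mathcal P(Z(0))$.
\end{lem}

\begin{proof}
Let $A(x):=\frac x{|x|}\frac{|x|^\beta}{1+|x|^\beta}$ and $A(0):=0$. This field is odd and is the gradient of a convex function. It satisfies $|A|\le1$ and
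\[|A(x)-A(x')|\lesssim\min\{1,|x-x'|^\beta\},\qquad\nabla A(x)\ge\tfrac\beta4|x|^{\beta-1}\one_{|x|\le1}\operatorname{Id}.\]
Set $\mathcal I:=N^{-2}\sum_{j,k}A(x_{jk})\cdot v_{jk}$ and $B:=A\ast\rho_N^t$. As $A$ and $K$ are odd,
\[\dot{\mathcal I}=\tfrac1{N^2}\sum_{j\ne k}v_{jk}\cdot\nabla A(x_{jk})v_{jk}+\tfrac1{N^2}\sum_{j\ne k}K(x_{jk})\cdot\big(B(x_j)-B(x_k)\big).\]
The first sum is at least $\frac\beta4\mathcal D$. By monotonicity, $x_{jk}\cdot(B(x_j)-B(x_k))\ge0$. By~\eqref{eq:beta} and the H\"older bound, each term of the second sum is therefore at least $-C$. It remains to integrate in time, since $|\mathcal I(t)|\le2\mathcal P(Z(t))\lesssim\mathcal P(Z(0))$ by~\eqref{eq:global}.
\end{proof}

\subsection{Entropy production}
Set $\psi_t:=\nabla_v\log f_t$ and
\[U_t(Z):=\sum_j\psi_t(z_j)\cdot\Big(\tfrac1N\sum_kK(x_{jk})-K\ast\rho_t(x_j)\Big).\]
To estimate this quantity we use Hoeffding's decomposition. For a symmetric kernel $g$, its degenerate part is
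\[\bar g(z,z'):=g(z,z')-\int g(z,\cdot)f_t-\int g(\cdot,z')f_t+\iint g\,f_t^{\otimes2}.\]
We need the following consequence of the inequality of Gin\'e, Lata\l a and Zinn~\cite[Corollary~3.4]{GLZ}, combined with decoupling~\cite{PM}. If $|\bar g|\le m$ and $\sup_z\int\bar g(z,\cdot)^2f_t\le\sigma^2$, then, with a universal constant $C$,
\begin{equation}\label{eq:GLZ}
f_t^{\otimes N}\Big(\Big|\sum_{j\ne k}\bar g(z_j,z_k)\Big|>C(N\sigma u+mu^2)\Big)\le Ce^{-u},\qquad1\le u\le N.
\end{equation}
Indeed, the four terms in their bound are at most of order $N\sigma u^{1/2}$, $N\sigma u$, $N^{1/2}\sigma u^{3/2}$ and $mu^2$.

\begin{lem}\label{lem:static}
There are $c>0$ and a jointly measurable function $Y_t(Z)$ such that, for all $t\le T$ and all configurations with distinct positions,
\[|U_t|\lesssim(1+\sqrt{\mathcal D})\,Y_t,\qquad0\le Y_t\lesssim N,\qquad\int e^{cY_t}f_t^{\otimes N}\lesssim1.\]
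\end{lem}

\begin{proof}
We omit the subscript $t$. Since $K$ is odd and $\int\psi f\,dv=0$, we have
\[U=\tfrac1N\sum_{j,k}\bar q(z_j,z_k),\qquad q(z,z'):=\tfrac12K(x-x')\cdot(\psi(z)-\psi(z')).\]
Let $q_0$ be the restriction of $q$ to $|x-x'|>\frac12$. For $n\ge1$, let $q_n$ be its restriction to $2^{-n-1}<|x-x'|\le2^{-n}$. This decomposes $U=\sum_{n\ge0}U^n$. Fix $n$ and write $\eta:=2^{-n}$. By~\eqref{eq:reg},
\[|q_n|\lesssim\eta^{-\alpha},\qquad\sup_z\int|q_n(z,\cdot)|f\lesssim\eta^{d-\alpha},\qquad\sup_z\int q_n(z,\cdot)^2f\lesssim\eta^{d-2\alpha}.\]
Let $S_n\le N$ be the square root of the number of ordered pairs $j\ne k$ with $|x_{jk}|\le\eta$. We split the proof into two steps.

\step1 Tail bounds under $f^{\otimes N}$.\\
The diagonal terms contribute $O(\eta^{d-\alpha})$ to $U^n$. As $d\ge2$, for $1\le u\le N\eta$, the inequality~\eqref{eq:GLZ} gives
\[|U^n|\lesssim\eta^{\frac d2-\alpha}u+\eta^{-\alpha}u^2/N\lesssim\eta^{1-\alpha}u\]
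outside a set of measure $Ce^{-u}$. Applied to $g=\one_{|x-x'|\le\eta}$ with $1\le u\le N$, it similarly gives $S_n^2\lesssim N^2\eta^d+N\eta^{d/2}u+u^2$, hence $S_n\le C_1(N\eta+u)$ for some constant $C_1$. The variables
\[Y_n':=\min\{\eta^{\alpha-1}|U^n|,\,N\eta\},\qquad Y_n'':=(S_n-C_1N\eta)_+\]
thus have exponential tails, uniformly in $n$ and $N$. Both are at most $N$.

\step2 Deterministic bound.\\
For $n\ge1$, we have $|q_n(z,z')|\lesssim\eta^{-\alpha}(|v-v'|+\eta)$. By the Cauchy--Schwarz inequality,
\[\tfrac1N\sum_{j\ne k}|q_n(z_j,z_k)|\,\lesssim\,\eta^{-\alpha}S_n(\eta^{1-\beta}\mathcal D)^{\frac12}+\eta^{1-\alpha}S_n^2/N.\]
The centering terms contribute $O(N\eta^{d-\alpha})$ to $U^n$. As $\kappa\le1-\alpha$, we deduce
\[|U^n|\lesssim\eta^\kappa(1+\sqrt{\mathcal D})(Y_n''+N\eta).\]
This also holds for $n=0$, since $|U^0|\lesssim N$. Now either $Y_n'=N\eta$ or $|U^n|=\eta^{1-\alpha}Y_n'$. In both cases,
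\[|U^n|\lesssim\eta^\kappa(1+\sqrt{\mathcal D})(Y_n'+Y_n'').\]
We set $Y:=\sum_n2^{-\kappa n}(Y_n'+Y_n'')$. Its exponential moment is bounded by Step~1 and Jensen's inequality.
\end{proof}

\subsection{Proof of Theorem~\ref{th:ent}}
As $\mathcal D$ is random and only integrable in time, we apply Gr\"onwall's inequality along trajectories, before taking expectations. Let $Z(0)$ have law $F_N^\circ$, and set
\[\ell_t:=\log\big(F_N^t/f_t^{\otimes N}\big)(Z(t)),\]
so that $H_N(t)=\E[\ell_t]$. By Lemma~\ref{lem:global}, $F_N^t(Z(t))$ is constant in time. The Vlasov equation then gives $\dot\ell_t=-U_t(Z(t))$.

Choose $R$ such that $\int e^{\theta(1+|v|)}f^\circ=e^{\theta R}$, write $\mathcal P_0:=\mathcal P(Z(0))$, and define
\[\xi_t:=\big(cY_t(Z(t))-\ell_t\big)_+,\qquad\xi_*:=\big(\theta N(\mathcal P_0-R)-\ell_0\big)_+.\]
For every $h\ge0$ we have $\E[e^{-\ell_t}h(Z(t))]\le\int hf_t^{\otimes N}$. Hence $\E[e^{\xi_t}]\lesssim1$ by Lemma~\ref{lem:static}, and $\E[e^{\xi_*}]\le2$. By Minkowski's inequality, the variable
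\[\Xi:=\xi_*+\Big(\int_0^T\xi_t^2\,dt\Big)^{\frac12}\]
satisfies $\E[\Xi^m]^{1/m}\lesssim m$ for all $m\ge2$. Therefore $\E[e^{c'\Xi}]\lesssim1$ for some $c'>0$.

By Lemma~\ref{lem:static}, we have
\[\tfrac d{dt}(\ell_t)_+\,\lesssim\,(1+\sqrt{\mathcal D})\big((\ell_t)_++\xi_t\big).\]
On the event $\{\mathcal P_0\le2R\}$, Lemma~\ref{lem:mor} gives $\int_0^T\mathcal D\lesssim1$. The Gr\"onwall and Cauchy--Schwarz inequalities then yield
\begin{equation}\label{eq:path}
\sup_{t\le T}(\ell_t)_+\,\lesssim\,(\ell_0)_++\Xi.
\end{equation}
On the event $\{\mathcal P_0>2R\}$, we use instead $Y_t\lesssim N$ and Lemma~\ref{lem:mor} to get
\[\sup_{t\le T}|\ell_t-\ell_0|\,\lesssim\,N\mathcal P_0\,\le\,2N(\mathcal P_0-R)\,\lesssim\,(\ell_0)_++\xi_*.\]
Hence~\eqref{eq:path} holds almost surely.

Since $\E[(\ell_0)_+]\le H_N(0)+1$, taking expectations proves~\eqref{eq:H}. If $F_N^\circ=(f^\circ)^{\otimes N}$, then $\ell_0=0$, and~\eqref{eq:path} gives $\E[e^{(p-1)\ell_t}]\lesssim1$ for $p-1>0$ small enough. This is~\eqref{eq:Lp}.\qed

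\begin{thebibliography}{99}

\bibitem{BH} W.~Braun and K.~Hepp. The Vlasov dynamics and its fluctuations in the $1/N$ limit of interacting classical particles. \emph{Comm. Math. Phys.} 56 (1977).

\bibitem{BGSW} Y.~Brenier, W.~Gangbo, G.~Savar\'e, and M.~Westdickenberg. Sticky particle dynamics with interactions. \emph{J. Math. Pures Appl.} 99 (2013).

\bibitem{BDJ} D.~Bresch, M.~Duerinckx, and P.-E.~Jabin. A duality method for mean-field limits with singular interactions. arXiv:2402.04695.

\bibitem{CH} M.~Chae and S.-Y.~Ha. New Lyapunov functionals of the Vlasov--Poisson system. \emph{SIAM J. Math. Anal.} 37 (2006).

\bibitem{CKSTT} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, and T.~Tao. Global existence and scattering for rough solutions of a nonlinear Schr\"odinger equation on $\R^3$. \emph{Comm. Pure Appl. Math.} 57 (2004).

\bibitem{CDL} G.~Crippa and C.~De Lellis. Estimates and regularity results for the DiPerna--Lions flow. \emph{J. Reine Angew. Math.} 616 (2008).

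\bibitem{PM} V.~H. de la Pe\~na and S.~J. Montgomery-Smith. Decoupling inequalities for the tail probabilities of multivariate $U$-statistics. \emph{Ann. Probab.} 23 (1995).

\bibitem{DL} R.~J. DiPerna and P.-L.~Lions. Ordinary differential equations, transport theory and Sobolev spaces. \emph{Invent. Math.} 98 (1989).

\bibitem{Dob} R.~L. Dobrushin. Vlasov equations. \emph{Funct. Anal. Appl.} 13 (1979).

\bibitem{DJa} M.~Duerinckx and P.-E.~Jabin. A duality method for mean-field limits with singular interactions: the 2D Vlasov--Poisson equation and fluctuations. arXiv:2608.04104.

\bibitem{DJb} M.~Duerinckx and P.-E.~Jabin. Approximate Liouville flow method for mean field. arXiv:2612.40996.

\bibitem{GLZ} E.~Gin\'e, R.~Lata\l a, and J.~Zinn. Exponential and moment inequalities for $U$-statistics. In \emph{High Dimensional Probability II}, Birkh\"auser, 2000.

\bibitem{Hau} M.~Hauray. Mean field limit for the one dimensional Vlasov--Poisson equation. arXiv:1309.2531.

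\bibitem{HJ07} M.~Hauray and P.-E.~Jabin. $N$-particles approximation of the Vlasov equations with singular potential. \emph{Arch. Ration. Mech. Anal.} 183 (2007).

\bibitem{HJ15} M.~Hauray and P.-E.~Jabin. Particle approximation of Vlasov equations with singular forces: propagation of chaos. \emph{Ann. Sci. \'Ec. Norm. Sup\'er.} 48 (2015).

\bibitem{HLa} Z.~He and Z.~Lin. The mean-field limit for the three-dimensional Coulomb system with independent initial data. arXiv:2612.42283.

\bibitem{HLb} Z.~He and Z.~Lin. The Newtonian mean-field limit with independent initial data. arXiv:2612.43694.

\bibitem{HJBV} T.~D. Hocking, A.~Joulin, F.~Bach, and J.-P.~Vert. Clusterpath: an algorithm for clustering using convex fusion penalties. In \emph{Proc. 28th International Conference on Machine Learning}, 2011.

\bibitem{JW} P.-E.~Jabin and Z.~Wang. Mean field limit and propagation of chaos for Vlasov systems with bounded forces. \emph{J. Funct. Anal.} 271 (2016).

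\bibitem{Pfa} K.~Pfaffelmoser. Global classical solutions of the Vlasov--Poisson system in three dimensions for general initial data. \emph{J. Differential Equations} 95 (1992).

\bibitem{Ser} S.~Serfaty. Mean field limit for Coulomb-type flows. With an appendix by M.~Duerinckx and S.~Serfaty. \emph{Duke Math. J.} 169 (2020).

\bibitem{Szn} A.-S.~Sznitman. Topics in propagation of chaos. In \emph{Lecture Notes in Math.} 1464, Springer, 1991.

\end{thebibliography}

\end{document}
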